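\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{cor}[subsubsection]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[subsubsection]{Remark}
\numberwithin{equation}{section}

\newcommand{\ssec}{\subsection}
\newcommand{\sssec}{\subsubsection}
\newcommand{\on}{\operatorname}
\newcommand{\BA}{\mathbb A}
\newcommand{\BP}{\mathbb P}
\newcommand{\BF}{\mathbb F}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\Ql}{\mathbb Q_\ell}
\newcommand{\CA}{\mathcal A}
\newcommand{\CC}{\mathcal C}
\newcommand{\CD}{\mathcal D}
\newcommand{\CG}{\mathcal G}
\newcommand{\CL}{\mathcal L}
\newcommand{\CM}{\mathcal M}
\newcommand{\CN}{\mathcal N}
\newcommand{\CO}{\mathcal O}
\newcommand{\CQ}{\mathcal Q}
\newcommand{\CX}{\mathcal X}
\newcommand{\fA}{\mathfrak A}
\newcommand{\fG}{\mathfrak G}
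\newcommand{\fM}{\mathfrak M}
\newcommand{\Ch}{\on{C}_*}
\newcommand{\Comb}{\on{Comb}}
\newcommand{\gl}{\on{gl}}
\newcommand{\ev}{\on{ev}}
\newcommand{\wt}{\widetilde}
\newcommand{\ol}{\overline}

\begin{document}

\title[Manin's conjecture for cubic surfaces of rank one]
{Manin's conjecture for cubic surfaces \\ of Picard rank one over $\BF_q(t)$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section*{Introduction}

\ssec{What is proved here?}

\sssec{}

In \cite{Ga} and \cite{GL}, the Tamagawa number of a semi-simple group over a function field is read off from the cohomology of
$\on{Bun}_G$. The counterpart of this problem for Fano varieties is Manin's conjecture \cite{FMT}, \cite{Pe}.
There the role of $\on{Bun}_G$ is played by the spaces of sections of a Fano fibration, one for each degree. The first thing to
establish is that their cohomology settles down as the degree grows.

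The standard test case is a cubic surface. A general cubic surface has Picard rank one, carries no line and no conic bundle, and is
not rational. In this paper we prove the asymptotic formula for such surfaces over $\BF_q(t)$, in large characteristic.

\sssec{}

Let $X\subset\BP^3$ be a smooth cubic surface over $k(t)$, where $k$ is algebraically closed. It is given by a form $F$
whose coefficients are coprime polynomials of maximal degree $h$. We impose the following condition:

\smallskip

\noindent$(*)$ \emph{$\on{Pic}(X)$ has rank one, and no point of $X(k(t))$ lies on one of the $27$ geometric lines.}

\smallskip

It holds when the Galois group of $k(t)$ is transitive on the lines, hence for a general $F$ of any degree $h\geq1$. It also holds for
$a_0x_0^3+\dots+a_3x_3^3$ with $a_i$ non-constant, square-free and pairwise coprime: here the lines form three orbits of nine, each cut out by three planes.

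For $X$ defined over $K=\BF_q(t)$, let $N_X(e)$ be the number of points of $X(K)$ of height $q^e$. This is the anticanonical height.

\begin{thm}\label{t:main}
There exist absolute constants $p_0$, $m$ and $\delta>0$ with the following property. Let $q$ be a power of a prime $p\geq p_0$, and let
$X$ be a smooth cubic surface over $K$ that satisfies $(*)$ over $\ol\BF_q(t)$.

\smallskip

\noindent{\em(a)} There are constants $c_e\geq0$, depending only on $X$ and on $e$ modulo $m$, such that
$$N_X(e)=c_e\, q^e+O_X(q^{(1-\delta)e}).$$

\noindent{\em(b)} Let $S$ be a finite set of places of good reduction. The number of points of height $q^e$ with prescribed reductions at the places in $S$ is
$$c_e\, q^e\prod_{v\in S}|X_v(\BF_v)|^{-1}+O_{X,S}(q^{(1-\delta)e}).$$

\noindent{\em(c)} If $X(K)\neq\emptyset$ and $q$ exceeds a bound depending only on $h$, then $c_e>0$ for some $e$.
\end{thm}

In particular, the number of points of height $\leq B$ is $O(B)$. In the situation of (c) it has exact order $B$, as Manin predicted.

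\begin{rem}
Two things are \emph{not} proved. We do not identify $c_e$ with Peyre's constant; point (b) gives only the expected dependence on
local conditions. And we do not prove positivity when $q$ is small compared with $h$.
\end{rem}

\ssec{The cohomological statement}

Let $M_e(\xi)$ be the space of sections of degree $e$ of the model of $X$, with a prescribed jet $\xi$ along a divisor $Z\subset\BP^1$.
We construct a map
$$\sigma:H_i(M_{e-\kappa}(\xi))\to H_i(M_e(\xi))$$
by attaching a rational curve of a fixed degree $\kappa$ in one fibre. Theorem \ref{t:stab} says that $\sigma$ is an isomorphism
as soon as $e$ exceeds a \emph{linear} function of $i$ and $\deg Z$, whose slopes are absolute. This also holds in characteristic $0$.
Theorem \ref{t:main} follows by the trace formula.

\ssec{Earlier work}

\sssec{}

The idea of deducing Manin's conjecture from the geometry and the homological stability of spaces of curves is due to Batyrev and to Ellenberg and Venkatesh.
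It was carried out for split quartic del Pezzo surfaces, on a subcone of the nef cone, in \cite{DLTT}. Split quintic surfaces are treated in \cite{BFG}, and
certain quartic del Pezzo fibrations of rank two in \cite{Ta}. These papers do obtain Peyre's constant. They rely on a
parametrization of sections by linear conditions, which a surface satisfying $(*)$ does not offer.

For cubic surfaces over function fields, upper bounds are proved in \cite{GH}, and an approximation to linear growth
in large characteristic in \cite{LG}. We know of no earlier asymptotic formula for a smooth cubic surface of Picard rank one with a rational point
over any global field. A comparison of holomorphic and continuous spheres in rationally connected varieties, after stabilization, appears in \cite{St}.

\sssec{}

We borrow several ideas. That a base point at a point with prescribed value is a single linear condition is the mechanism of
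bend-and-break in the form of \cite{JLR}. The local model of Sect.~\ref{ss:model} is a variant of Drinfeld's \cite{Dr}. Bounding
non-free sections by means of the surfaces that they sweep out goes back to \cite{LT}. Proving stability by showing that the stabilizing element
acts nilpotently on its own cone is the strategy of \cite{EVW}.

\ssec{Outline of the argument}

Let $V_e$ be the first homology group of the cone of $\sigma$ that is not yet known to vanish.

\sssec{}

We prescribe the value of the section at one more point and compactify by quasi-maps. The quasi-maps with a base point there form a
hyperplane section. By Artin vanishing, this section carries the homology in low degrees. By induction, only its top-dimensional
strata contribute to $V_e$, and these consist of sections with a conic or a cubic attached. So $V_e$ is spanned by the images of
finitely many operators $\zeta_a$, which attach a curve of class $a$.

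\sssec{}

The attached curve can slide along the section. Hence $\zeta_a$ depends only on the monodromy orbit of $a$. Since the Picard rank is one,
a power of $\zeta_a$ is the operator that attaches the curve defining $\sigma$. That operator is nilpotent on $V$. Therefore $V_e=0$.

\sssec{}

Part I supplies the geometry that allows us to ignore the rest of the boundary. Part II carries out the two steps above, and Part III counts points.

\ssec{Conventions}

\sssec{}

Until Sect.~\ref{s:count}, the field $k$ is algebraically closed, of characteristic $0$ or $p\geq p_0$. Here $p_0$ is an absolute constant that we enlarge finitely many
times. We put $C=\BP^1$ and write $|Z|$ for the degree of a divisor. The letter $A$ denotes constants that depend only on $h$.
A rational curve is \emph{free} (resp., \emph{very free}) if the tangent bundle is nef (resp., ample) on it; see \cite[Ch.~II]{Ko} for their deformation theory.

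\sssec{}\label{sss:conv}

If $Y$ has expected dimension $d$ and $\CG$ is a constructible complex on $Y$, we set
$$\Ch(Y,\CG)=R\Gamma_c(Y,\CG)(d)[2d],\qquad \Ch(Y)=\Ch(Y,\Ql),\qquad H_i=H^{-i}.$$
For $Y$ smooth of dimension $d$ this is ordinary homology. A subset of dimension $\leq d-c$ contributes to $\Ch(Y)$ in degrees $\geq 2c$.
The word ``degree'' means homological degree unless we say otherwise. As in \cite{Ga}, we work in the derived $\infty$-category, so cones are functorial.

We use the following fact repeatedly. Let $W$ be smooth, and let the stalks of $\CD$ live in degrees $\geq i$. Then $\Ch(W,\CD)$ lives in degrees $\geq i$.
Its $i$-th homology is unchanged if we shrink $W$ to a dense open subset. It is the sum, over the components of $W$, of the monodromy coinvariants of the generic stalks of $H_i(\CD)$.

\bigskip
\centerline{\bf Part I: The geometry of the space of sections}

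\section{Sections and levels}

In this section we show that most sections are very free, and we collect the facts about rational curves in the fibres that will be needed.

\ssec{Levels}

\sssec{}

Let $\CX\subset C\times\BP^3$ be the hypersurface $F=0$, with fibres $X_t$. Call $t$ \emph{good} if $X_t$ is smooth, and \emph{bad} otherwise.
The resultant of the partial derivatives of $F$ has degree $32h$ and vanishes exactly at the bad points. Let $Z_0$ be its divisor, with every multiplicity
increased by one. For any formal section $x$ of $\CX$ at a bad point $t$, the order $\rho_t(x)$ of $\nabla F(x)$ is less than the multiplicity of $t$ in $Z_0$.

The degree of a section $f$ is $e=\deg f^*\CO_{\BP^3}(1)$. Put
$$T_f=\ker\left(f^*T_{\BP^3}\overset{\nabla F(f)}\longrightarrow\CO(3e+h)\right).$$
This is a bundle of rank two and degree $e-h+\rho$, where $\rho=\sum_t\rho_t(f)\leq A$. The tangent space to the scheme of sections at $f$ is $H^0(T_f)$.
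Let $\mu(f)$ be the smaller of the degrees of the two summands of $T_f$.

\sssec{}

A \emph{level} is a pair $\xi=(Z,x)$, where $Z\geq Z_0$ is a divisor and $x$ is a section of $\CX$ over $Z$ that extends to the formal neighbourhood of $Z$.
Points of multiplicity one in $Z$ are called \emph{simple}; they are good.
Let $M_e(\xi)$ be the scheme of sections of degree $e$ that restrict to $x$.

The level determines $\rho$. Let $t\in Z$ have multiplicity $r$ and uniformizer $\pi$, and let $\wt x$ extend $x$. In an affine chart, the polynomial
$F(\wt x+\pi^ru)/\pi^{r+\rho_t}$ is linear and non-zero modulo $\pi$, because $r>\rho_t$. So $M_e(\xi)$ is a space of sections of a \emph{smooth} scheme over $C$,
whose relative tangent bundle along $f$ is $T_f(-Z)$. Its expected dimension is
$$d_e(\xi)=e-h+\rho+2-2|Z|.$$
We call $f$ \emph{unobstructed} if $H^1(T_f(-Z))=0$.

\ssec{Most sections are very free}

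\begin{prop}\label{p:free}
The sections $f$ of degree $e$ with $\mu(f)<e/20$ form a set of dimension at most $9e/10+A$.
\end{prop}

\begin{proof}
Put $b=\lceil19e/20\rceil-h$. For such $f$ the bundle $T_f(-b)$ has a non-zero section. Under $v\mapsto f\wedge v$, a section of $T_f(-b)$ is an element
$\omega\in\Lambda^2k^4\otimes k[t]_{\leq2e-b}$ that is killed by wedging with $f$ and by contraction with $\nabla F(f)$. Together with $F(f)=0$, these
are equations of degree $\leq3$ in at most $11(e+h+1)$ variables. Let $\wt W$ be an irreducible component of their zero locus on which, generically, $\omega\neq0$ and $f$
is nowhere zero. Let $W$ be its image in the space of sections. It suffices to bound $\dim W$.

Let $n$ be the largest number of distinct good points $t_1,\dots,t_n$ such that evaluation $W\to\prod X_{t_j}$ is dominant.

\smallskip

\noindent\emph{Step 1: $n\leq e/10+A$.} On $W$ we have $\mu(f)\leq e/20+A$. So the differential of evaluation has rank at most $n+e/20+A$, and corank
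$c\geq n-e/20-A$. In characteristic $0$ we have $c=0$, and we are done.

In characteristic $p$, compose with finite linear projections $X_{t_j}\to\BP^2$ and adjoin general linear functions. This gives a dominant
generically finite map $\wt W\dashrightarrow(\BP^2)^n\times\BA^r$ whose differential has corank $\geq c$. The degree of such a map is at least $p^c$.
Its generic fibre consists of isolated points of a linear section of $\wt W$. By B\'ezout's theorem \cite[Ch.~12]{Fu},
$$p^c\leq\deg\wt W\leq3^{11(e+h+1)}.$$
For $p\geq3^{220}$ this gives $c\leq(e+h+1)/20$, which proves the claim.

\smallskip

\noindent\emph{Step 2.} Let $W'$ be a component of the geometric generic fibre of $W\to\prod X_{t_j}$, and suppose $\dim W'>0$. Condition $(*)$ persists
over the larger constant field. By the maximality of $n$, the sections in $W'$ sweep out a surface rather than all of $\CX$. Let $Y$ be a resolution of this surface, $\Phi$ the
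class of a fibre of $Y\to C$, and $L$ the pullback of $\CO_{\BP^3}(1)$. By $(*)$, every curve on $X$ is a multiple of the hyperplane class, so $\nu=L\cdot\Phi\geq3$.

A general $f\in W'$ lifts to $Y$, and $\dim W'\leq h^0(N_{f/Y})=f^2+1$. The class $L-\nu f$ is orthogonal to $\Phi$. By the Hodge index theorem,
$L^2-2\nu e+\nu^2f^2\leq0$. Since $L$ is nef, $f^2\leq2e/\nu\leq2e/3$. Thus
$$\dim W\leq2n+2e/3+1\leq9e/10+A.\qedhere$$
\end{proof}

\begin{cor}\label{c:dim}
The sections of degree $e$ form a scheme of dimension $\leq e+A$. If $e\geq500|Z|+A$, then $\dim M_e(\xi)\leq d_e(\xi)$, and the locus $\mu<e/20$ in $M_e(\xi)$ has dimension
$\leq d_e(\xi)-e/20$. This locus contains all obstructed sections.
\end{cor}

In the range of degrees that concerns us, we may therefore replace $M_e(\xi)$ by any open subset containing the locus $\mu\geq e/20$. We do so without further comment.

\ssec{Teeth}

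Let $S$ be a smooth cubic surface over $k$, with hyperplane class $L$. A \emph{tooth at $y\in S$} is a non-constant free map $\Gamma:\BP^1\to S$ with $\Gamma(0)=y$.
Put
$$w=|W(E_6)|,\qquad\gamma=2wL,\qquad\kappa=\deg\gamma=6w.$$
Let $\fA$ be the set of $100$ classes consisting of the $27$ conic classes, the $72$ twisted cubic classes, and $L$. An irreducible rational curve
of degree $2$ or $3$ has its class in $\fA$. It is free: either it is immersed with normal bundle of degree $\geq0$, or it is a cuspidal cubic, and then $T_S$ pulls back to an extension of $\CO$ by $\CO(3)$.

\begin{lem}\label{l:teeth}
{\em(a)} Any two points of $S$, possibly equal, are the images of $0$ and $\infty$ under a very free map of class $\gamma$.

\noindent{\em(b)} For $a\in\fA\cup\{\gamma\}$ and general $y\in S$, the teeth of class $a$ at $y$ form a non-empty irreducible variety.
\end{lem}

\begin{proof}
(a) The lines through a point lie in a tritangent plane. So some contraction $S\to\BP^2$ is an isomorphism near the point, and the point
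lies on a very free twisted cubic. If $b$ is a twisted cubic class, so is $2L-b$. Hence there is a tree of $2w$ very free twisted cubics, of total class
$\gamma$, with the two points on different components. Smooth it, keeping the two points fixed.

(b) The assertion is constructible on the moduli of marked cubic surfaces over $\BZ$, so we may assume that the characteristic is $0$. Non-emptiness is clear. Multiple covers
arise only for $a=\gamma$. The $n$-fold covers of curves of class $jL$, with $jn=2w$ and $n\geq2$, depend on $3j+2n-3<3jn-1$ parameters, so they are nowhere dense. Thus for general $y$, a dense
set of teeth at $y$ are birational onto an image that is smooth at $y$. These are parametrized rational curves of class $a-E$ on the blow-up of $S$ at $y$, a del Pezzo surface of degree two.
By \cite[Theorem 6.1]{Te}, on a del Pezzo surface of degree $\geq2$ the space of birational maps from $\BP^1$ of a given class is irreducible or empty.
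\end{proof}

\section{Quasi-maps}

Here we compactify $M_e(\xi)$. We show that, outside a set whose codimension is linear in $e$, the compactification is smooth over a product of local models, one for each base point.

\ssec{Admissible points}

Let $Q_e(\xi)\subset\BP(H^0(\CO(e))^4)$ be the closed subscheme defined by $F(f)=0$ and $f\wedge x\equiv0$ on $Z$. It contains $M_e(\xi)$ as the open subset of $f$ without zeros.
A point of $Q_e(\xi)$ consists of a \emph{base divisor} $D$ and a section $g$ of degree $e-|D|$. Call it \emph{admissible} if
$$H^1(T_g(-Z-3Z_0-6D))=0.$$

A point in the closure of $M_e(\xi)$ is the image of a stable map. This stable map consists of $g$ together with a connected vertical curve over each $t\in D$, whose degree is the multiplicity of $t$ in $D$.

\begin{prop}\label{p:bad}
If $e\geq1000|Z|$, the non-admissible points in the closure of $M_e(\xi)$ form a set of dimension at most $d_e(\xi)-e/2000+A$.
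\end{prop}

\begin{proof}
Put $n=|D|$. If a good point $t$ has multiplicity one in $D$, then $g(t)$ lies on a line of $X_t$. By $(*)$, for given $g$ this happens for only finitely many $t$. So for given $g$, the divisor $D$
depends on at most $n/2$ parameters.

The points with $n>e/200$ therefore form a set of dimension $\leq e-e/400+A$. By Proposition \ref{p:free}, those with $\mu(g)<(e-n)/20$ form a set of dimension $\leq9e/10+A$. All other
points are admissible, because for them $4|Z|+6n\leq(e-n)/20$. Finally, $d_e(\xi)\geq e-e/500-A$.
\end{proof}

\ssec{The local model}\label{ss:model}

\sssec{}

Let $(D,g)$ be admissible. Choose linear coordinates $(u,v)\in\BA^3\times\BA^1$ so that, at each $s\in D$, the order of $J=\partial F/\partial v$ along $g$ equals that of $\nabla F$. Choose the coordinate $t$
so that $D\subset\BA^1$. For $s\in D$, let $n_s$ be the order of $J$ along the quasi-map. It equals $\rho_s(g)$ plus twice the multiplicity of $s$ in $D$. Let $\pi$ be the monic equation of the part of $Z$ at $s$.

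Define a scheme $\CN_s$ of finite type as follows. An $R$-point consists of a monic polynomial $r\in R[t]$ of degree $n_s$, together with
$$u\in(R[t]/\pi r^3)^3,\qquad v\in R[t]/\pi r^2,$$
subject to the conditions
$$J(u,v)\equiv r\cdot(\text{unit})\bmod\pi r^2,\qquad F(u,v)\equiv0\bmod\pi r^3,\qquad(u,v)\wedge x\equiv0\bmod\pi.$$
Given the first condition, the second does not depend on the lift of $v$. Let $\CN_s^\circ$ be the open subset where $(u,v)$ has no zero along $r$.

\sssec{}

Let $Q^+$ classify a quasi-map $f\in H^0(\CL)^4$ together with, for each $s$, a polynomial $r_s$ and a trivialization of $\CL$ along $\pi r_s^3$. We require that $J(f)/r_s$ be invertible along $\pi r_s$,
and that every zero of $f$ be a root of some $r_s$. The map $Q^+\to Q_e(\xi)$ is smooth, by Hensel's lemma. Our point lifts to $Q^+$ with $r_s=(t-s)^{n_s}$. Truncation defines a map
$$Q^+\to\prod_s\CN_s,$$
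under which the preimage of $\prod_s\CN_s^\circ$ is the preimage of $M_e(\xi)$.

\begin{prop}\label{p:model}
This map is smooth at every such lift of the admissible point.
\end{prop}

\begin{proof}
Let $R'\to R$ be a small extension of local Artin algebras, with kernel $I$. Suppose we are given an $R$-point of $Q^+$ and a lift to $R'$ of its image.

Lifts to $Q^+(R')$ exist locally on $C$. Away from $D$ this holds because we are dealing with sections of a smooth scheme. Near $s\in D$, choose any lift $(u,v)$ compatible with the given point of $\CN_s$.
Then $F(u,v)\in I\cdot\pi r^3$, and $J(u,v)$ is $r$ times a unit. Replace $v$ by $v-F/J$. This solves the equation and does not change $v$ modulo $\pi r^2$.

The local lifts form a torsor under a coherent sheaf on $C$. Away from $D$, this sheaf is $T_g(-Z)$. Near $s$, it is the kernel of $dF$ on $\pi r^3\CO^3\oplus\pi r^2\CO$, modulo $\pi r^3\CO\cdot f$.
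It maps to $T_g$ with torsion kernel, and its image contains $T_g(-Z-3Z_0-6D)$. So its $H^1$ vanishes, and a global lift exists.
\end{proof}

\begin{rem}\label{r:family}
The proof applies unchanged to a family of nodal curves over a base $\mathsf S$ that agrees with $C\times\mathsf S$ near $D$ and the bad points, and whose vertical components carry no base points. If the corresponding $H^1$ vanishes,
then $Q^+$ is smooth over $\mathsf S\times\prod_s\CN_s$.
\end{rem}

\bigskip
\centerline{\bf Part II: Homological stability}

\section{Gluing operators}

In this section we define the operators that attach vertical curves, record the relations among them, and state the stability theorem.

\ssec{The formalism}

\sssec{}

Let $\fM$ be the stack of nodal genus zero curves $C'$ with a degree one map to $C$ that is an isomorphism over the multiple points of $Z$, and with a marked point above each simple point of $Z$.
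It is smooth, and $C'=C$ is a dense open point of it. Let $\fG\to\fM$ classify unobstructed maps $C'\to\CX$ over $C$ of level $\xi$. This morphism is smooth.

Let $Y$ be a smooth scheme mapping to the fibre of $\fG$ over $C'$, in total degree $e$. Choose a one-parameter smoothing of $C'$. Specialization for the $!$-direct image gives the \emph{gluing map}
$$\Ch(Y)\to\Ch(M_e(\xi)).$$

\sssec{}

Let $\CA$ be the $*$-direct image of $\Ql$ from the open point of $\fM$. Then $H^0(\CA)=\Ql$. By smooth base change, the gluing map is dual to
$$R\Gamma(M_e(\xi))\to R\Gamma(Y)\otimes\CA_{C'}\to R\Gamma(Y),$$
where on cohomology the second arrow is projection to $H^0(\CA_{C'})$. The gluing maps have the following two properties on homology.

\smallskip

\noindent(G1) They do not depend on the smoothing. Moreover, suppose $Y\times W$ maps to $\fG$, where $W$ is connected and the curve $C'$ depends only on the point of $W$.
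Then all the slices $Y\times\{\text{pt}\}$ have the same gluing map. Indeed, each is dual to the projection to $H^*(Y)\otimes H^0(W,\CA)$.

\smallskip

\noindent(G2) Smoothing the nodes in two stages gives the same map as smoothing them at once. This follows from (G1) and the transitivity of specialization over a two-dimensional base.

\smallskip

The same constructions apply when the curves carry a further, moving, marked point with a tooth at its image. They can also be performed relative to a smoothing at a different point of $C$.
So gluing maps at one point act on the cone of a gluing map at another point, and (G1) and (G2) hold on the homology of that cone.

\ssec{Bubbles}

Let $t\notin Z$. For $y\in X_t$, write $(\xi,y)$ for the level obtained by adding the condition $f(t)=y$. Let $\phi$ denote any map that forgets such extra data.

A \emph{bubble} from $y$ to $y'$ is a two-pointed genus zero stable map $\Gamma$ to $X_t$, with free components, that sends the marked points to $y$ and $y'$. Attaching it to an unobstructed
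section gives an unobstructed map. We obtain
$$\tau_\Gamma:\Ch(M_e(\xi,y))\to\Ch(M_{e+\deg\Gamma}(\xi,y')).$$

A tooth $\Gamma$ at $y$ gives two operators. First, attaching it at $t$ gives
$$z_\Gamma:\Ch(M_e(\xi,y))\to\Ch(M_{e+\deg\Gamma}(\xi)).$$
Second, attaching it to a contracted component that carries both marked points gives a bubble from $y$ to $y$. We denote the resulting operator by $\sigma_\Gamma$.

\begin{lem}\label{l:rel}
The following hold on homology, and on the homology of the cone of a gluing map at another point.

\noindent{\em(a)} $\phi\,\sigma_\Gamma=z_\Gamma$. For an irreducible bubble $\Gamma$, also $\phi\,\tau_\Gamma=z_\Gamma$.

\noindent{\em(b)} $\sigma_\Gamma$ depends only on the connected component of $\Gamma$ in the space of teeth at $y$. Further,
$\sigma_\Gamma\sigma_{\Gamma'}=\sigma_{\Gamma'}\sigma_\Gamma=\sigma_{\Gamma''}$ for a tooth $\Gamma''$ at $y$ of class $[\Gamma]+[\Gamma']$.

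\noindent{\em(c)} Let $\Gamma$ be an irreducible bubble, and let $\Gamma^{\on{op}}$ be $\Gamma$ with the marked points exchanged. Then $\tau_{\Gamma^{\on{op}}}\tau_\Gamma=\sigma_\Gamma^2$.
\end{lem}

\begin{proof}
For (a), forget the marked point in a smoothing. For (b), attach $\Gamma$ and $\Gamma'$ to a contracted four-pointed curve varying in $\ol M_{0,4}$. By (G2), two of the boundary points
give the two products. At the third, $\Gamma$ and $\Gamma'$ lie on a branch that can be smoothed to a tooth at $y$. Now apply (G1).
For (c), let the node joining the two copies of $\Gamma$ move along both copies until it reaches the outer marked points. The limit is the bubble that defines $\sigma_\Gamma^2$.
\end{proof}

\ssec{The stability theorem}\label{ss:stab}

\sssec{}

Suppose that $Z$ has a simple point, which we call $\infty$. Let $\Gamma_0$ be any tooth of class $\gamma$ at $x(\infty)$; one exists by Lemma \ref{l:teeth}(a). Put
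$$\sigma=\sigma_{\Gamma_0},\qquad\Delta_e(\xi)=\on{Cone}\big(\sigma:\Ch(M_{e-\kappa}(\xi))\to\Ch(M_e(\xi))\big).$$

We fix a model for $\sigma$. Let $\CC\to\BA^1$ be obtained from $C\times\BA^1$ by blowing up $(\infty,0)$, and then a general point of the exceptional curve.
Let $\CM\to\BA^1$ be the space of sections of level $\xi$ on this family. On the special fibre we require the first exceptional curve to be contracted and the second to be a tooth of class $\gamma$.
Then $\CM$ is constant with fibre $M_e(\xi)$ over $\BA^1-0$. Its special fibre is the product of $M_{e-\kappa}(\xi)$ and the smooth variety of such teeth.
The map $\sigma$ is the Gysin map of the \emph{slice} $M_{e-\kappa}(\xi)\times\{\Gamma_0\}$, followed by specialization. This description also covers obstructed sections.

Put $N=600w$ and $\beta=10N$.

\begin{thm}\label{t:stab}
There is a constant $A_0$, depending only on $h$, such that $\Delta_e(\xi)$ lives in degrees $>i$ whenever $i\geq-1$ and
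\begin{equation}\label{e:range}
e\geq1000|Z|+\beta(i+1)+A_0.
\end{equation}
In particular, $\sigma$ is an isomorphism on $H_{i-1}$ in this range.
\end{thm}

\section{Reduction to a generation statement}\label{s:reduction}

We prove Theorem \ref{t:stab} by induction on $i$, for all levels at once. The case $i=-1$ is Corollary \ref{c:dim}. In this section we carry out the induction step, assuming
Proposition \ref{p:gen}, which is proved in Sect.~\ref{s:gen}.

\ssec{Sliding the teeth}

\sssec{}

Fix $i\geq0$, and fix $\xi$ and $e$ satisfying \eqref{e:range}. All degrees $e'$ considered below lie in $[e-3N,e]$. By induction, $\Delta_{e'}(\xi)$ and all the $\Delta_{e'}(\xi,y)$ live in degrees $\geq i$. Put
$$V_{e'}=H_i(\Delta_{e'}(\xi)),\qquad V_{e'}(y)=H_i(\Delta_{e'}(\xi,y)).$$
We must show that $V_e=0$.

The complexes $\Delta_{e'}(\xi,y)$ are the stalks of a complex $\CD$ on $\CX|_{C-Z}$, and $\Ch(X_t,\CD)=\Delta_{e'}(\xi)$ for each $t$. By Sect.~\ref{sss:conv},
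\begin{equation}\label{e:onto}
\phi:V_{e'}(y)\to V_{e'}\ \text{ is surjective for general }y\in X_t.
\end{equation}

\sssec{}

Let $\wt C\to C-Z$ be the connected Galois cover that trivializes the Picard groups of the fibres, and let $G\subset W(E_6)$ be its group. For $a\in\fA\cup\{\gamma\}$, let $P_a$ classify
a point of $\wt C$, lying over some $t$, together with a tooth $\Gamma$ of class $a$ in $X_t$. Put
$$\Comb^a_{e'}=\{(f,\Gamma)\in M_{e'}(\xi)\times P_a\mid f(t)=\Gamma(0)\}.$$
We have the forgetful map $\phi:\Comb^a_{e'}\to M_{e'}(\xi)$. Smoothing the node gives a map $\gl:\Ch(\Comb^a_{e'})\to\Ch(M_{e'+\deg a}(\xi))$. Both commute with $\sigma$.
Let $V^a_{e'}$ be the $i$-th homology of the cone of $\sigma$ on $\Ch(\Comb^a_{e'})$.

\begin{lem}
The map $\phi:V^a_{e'}\to V_{e'}$ is an isomorphism.
\end{lem}

\begin{proof}
The cone in question is $\Ch(P_a,\ev^*\CD)$, where $\ev:P_a\to\CX\times_C\wt C$ is evaluation at $0$. This map is smooth, and its general fibre is irreducible by Lemma \ref{l:teeth}(b). By
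Sect.~\ref{sss:conv}, $V^a_{e'}$ is the $i$-th homology of $\Ch(\CX\times_C\wt C,\CD)=\Delta_{e'}(\xi)\otimes\Ch(\wt C)$. This is $V_{e'}$, since $\wt C$ is connected.
\end{proof}

Define
$$\zeta_a=\gl\circ\,\phi^{-1}:V_{e'}\to V_{e'+\deg a}.$$
Deck transformations show that $\zeta_a$ depends only on the $G$-orbit of $a$. Restricting to a fibre of $\Comb^a_{e'}\to P_a$, we get
\begin{equation}\label{e:zeta}
z_\Gamma=\zeta_a\,\phi\quad\text{on }V_{e'}(y)
\end{equation}
for every tooth $\Gamma$ of class $a$ at any point $y$.

\begin{lem}\label{l:power}
The operators $\zeta_a$, $a\in\fA$, commute, and $\zeta_a^{6w/\deg a}=\zeta_\gamma$.
\end{lem}

\begin{proof}
Take $y$ general. By \eqref{e:zeta} and Lemma \ref{l:rel}(a), $\phi\,\sigma_\Gamma=\zeta_{[\Gamma]}\,\phi$ for teeth $\Gamma$ at $y$. By \eqref{e:onto} and Lemma \ref{l:rel}(b), the $\zeta_a$ commute, and
$\zeta_{a_1}\cdots\zeta_{a_n}=\zeta_\gamma$ whenever $\sum a_j=\gamma$.

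By $(*)$, the $G$-invariant classes are the multiples of $L$. So $\sum_{g\in G}ga=(|G|\deg a/3)L$. Repeating this sum $6w/(|G|\deg a)$ times writes $\gamma$ as a sum of $6w/\deg a$ conjugates of $a$.
\end{proof}

\ssec{Nilpotence}

\begin{lem}\label{l:nilp}
$\zeta_\gamma^2=0$.
\end{lem}

\begin{proof}
As $\gamma$ is $G$-invariant, we may omit the cover $\wt C$ from the definition of $\Comb^\gamma$. We first define a map
$$s:H_*(M_{e'}(\xi))\to H_*(\Comb^\gamma_{e'}).$$
Attach at $\infty$ a contracted component that carries the marked point over $\infty$ and the moving point, the latter with the tooth $\Gamma_0$. Then smooth only the node joining this component to $C$.

We have $\phi s=\on{id}$, because $\phi$ extends over the smoothing. We have $\gl s=\sigma$ by (G2). Finally, $s\sigma=\sigma s$ by (G1): the two sides are two boundary points of $\ol M_{0,4}$, as in Lemma \ref{l:rel}(b).

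Consider the exact sequence
$$H_i(M_{e'}(\xi))\overset{\iota}\to V_{e'}\overset{\partial}\to H_{i-1}(M_{e'-\kappa}(\xi))\overset{\sigma}\to H_{i-1}(M_{e'}(\xi))$$
and its analogue for $\Comb^\gamma$. The maps $\phi$ and $\gl$ are compatible with these sequences. For $c\in H_i(M_{e'}(\xi))$ we have
$$\zeta_\gamma\iota c=\gl\iota sc=\iota\sigma c=0.$$
So $\zeta_\gamma$ kills the image of $\iota$.

Now let $v\in V_{e'}$. Since $\sigma s\partial v=s\sigma\partial v=0$, there is $\wt v\in V^\gamma_{e'}$ with $\partial\wt v=s\partial v$. Then $v-\phi\wt v$ lies in the image of $\iota$, so $\zeta_\gamma v=\gl\wt v$. Hence
$$\partial\zeta_\gamma v=\gl s\partial v=\sigma\partial v=0.$$
So $\zeta_\gamma$ takes values in the image of $\iota$, and its square is zero.
\end{proof}

\ssec{End of the induction step}

\begin{prop}\label{p:gen}
For $e-3N+3\leq e'\leq e$ we have $V_{e'}=\sum_{a\in\fA}\zeta_a(V_{e'-\deg a})$.
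\end{prop}

Apply this proposition $N$ times. It shows that $V_e$ is spanned by the images of monomials of length $N=100\cdot6w$ in the $\zeta_a$. In each such monomial some $\zeta_a$ occurs at least $6w$ times.
By Lemma \ref{l:power}, the monomial is divisible by $\zeta_\gamma^2$. By Lemma \ref{l:nilp}, it vanishes. So $V_e=0$, which proves Theorem \ref{t:stab}.

\section{Proof of the generation statement}\label{s:gen}

We keep the assumptions of Sect.~\ref{s:reduction}. Fix $t_0\notin Z$ and a general point $x_0\in X_{t_0}$; in particular, $x_0$ lies on no line. Put $\xi'=(\xi,x_0)$ and $d=d_{e'}(\xi')$.
We will show that $V_{e'}(x_0)$ is spanned by the images of the maps $\tau_\Gamma$, where $\Gamma$ runs over irreducible bubbles of degree $2$ or $3$ ending at $x_0$.
This implies Proposition \ref{p:gen}, by \eqref{e:onto}, \eqref{e:zeta} and Lemma \ref{l:rel}(a).

\ssec{The Lefschetz hyperplane}

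\sssec{}

On $Q=Q_{e'}(\xi')$ we have $f(t_0)=\lambda\, x_0$ for a linear form $\lambda$. Let $B=\{\lambda=0\}$ be the locus with a base point at $t_0$. Denote the embeddings by $\mathsf i:B\to Q$ and $\mathsf j:M_{e'}(\xi')\to Q$, and put
$$\CG=\mathsf i^!\,\mathsf j_!\,\Ql.$$
We normalize $\Ch(-,\CG)$ using $d$.

The scheme $Q-B$ is affine, and the support of $\mathsf j_!\Ql$ has dimension $\leq d$. By Artin vanishing,
\begin{equation}\label{e:lef}
\Ch(B,\CG)\to\Ch(M_{e'}(\xi'))\ \text{ is an isomorphism in degrees }\leq d-2.
\end{equation}

The complex $\CG[1]$ is the restriction to $B$ of the direct image of $\mathsf j_!\Ql$ under the affine map $Q-B\to Q$. The relative form of Artin's theorem gives
\begin{equation}\label{e:supp}
\dim\on{supp}H^n(\CG)\leq d+1-n.
\end{equation}
Consequently, a locally closed subset that meets the support of $\CG$ in dimension $\leq d-1-c$ contributes to $\Ch(B,\CG)$ in degrees $\geq c$.

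\sssec{}

Let $S_n\subset B$ be the set of admissible points with base divisor $nt_0$. It is open in $M_{e'-n}(\xi)$, and has dimension $d+2-n$. Let $E_n$ be the smooth variety of sections of $\CX$ over the divisor $6nt_0$.
By admissibility, the evaluation map $\ev:S_n\to E_n$ is smooth.

\begin{lem}\label{l:local}
{\em(a)} The stalk of $\CG$ vanishes at admissible points that have a base point other than $t_0$.

\noindent{\em(b)} Zariski-locally on $E_n$, the restriction of $\CG$ to $S_n$ is the pullback of a complex on $E_n$.
\end{lem}

\begin{proof}
Use Proposition \ref{p:model}. On $Q^+$, the sheaf $\mathsf j_!\Ql$ is the pullback of the external product of the extensions by zero from the $\CN_s^\circ$. The subscheme $B$ is the preimage of a closed subscheme of $\CN_{t_0}$.
So $\CG$ is the pullback of an external product in which the factors for $s\neq t_0$ are unchanged. These factors vanish at base points, which gives (a).

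For (b), restrict to the open subset of $E_n$ where a chosen $J$ and a chosen coordinate of $g$ do not vanish at $t_0$. Over this subset, $S_n$ lifts to $Q^+$: take $r=(t-t_0)^{2n}$, and choose the trivialization in which that coordinate
of $g$ equals $1$. The resulting map to $\CN_{t_0}$ depends only on $g$ modulo $(t-t_0)^{5n+1}$.
\end{proof}

By Proposition \ref{p:bad}, the non-admissible points contribute in degrees $\geq i+2$, provided $A_0$ is large enough. Together with Lemma \ref{l:local}(a), this shows that in \eqref{e:lef}, in degrees $\leq i$,
we may replace $B$ by any open subset that contains all the $S_n$. The same is true with $e'-\kappa$ in place of $e'$.

\ssec{Passing to the cone}

\sssec{}

Enlarge the family $\CM\to\BA^1$ of Sect.~\ref{ss:stab}, taken for the level $\xi'$, to a family $\CQ$ by allowing base points away from $\infty$ and the exceptional curves. Define $B$, $\CG$ and $S_n$ for $\CQ$ as above.

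Admissibility on the nodal fibre is equivalent to admissibility on its main component. Indeed, the tangent bundle of $X_\infty$, twisted down by the marked point, has no $H^1$ on the bubble, and its sections vanish at the node.
By Remark \ref{r:family}, there is an open subset $U\subset B$, containing all the $S_n$, near which $\CQ$ has charts that are smooth over $\BA^1\times\CN_{t_0}$. We may assume that the slice is also smooth over $\CN_{t_0}$ in these charts.

On $U$, the formation of $\CG$ therefore commutes with restriction to the generic fibre and to the slice. Moreover, Lemma \ref{l:local}(b) holds with one and the same complex on $E_n$ for the whole family.

For a locally closed $Y\subset U$, the Gysin map of the slice and specialization define $\sigma$ on $\Ch(Y,\CG)$. Let $\Delta(Y)$ be its cone. By \eqref{e:lef} and the paragraph after Lemma \ref{l:local},
$$H_i(\Delta(U))\simeq V_{e'}(x_0).$$
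A stratification of $U$ induces a filtration of $\Delta(U)$. The points outside the $S_n$ contribute in degrees $>i$. By \eqref{e:supp}, so do the $S_n$ with $n>i+3$.

\sssec{}\label{sss:estimate}

The stratum $S_1$ does not meet the support of $\CG$, because there is no line through $x_0$.

Let $2\leq n\leq i+3$. Stratify $E_n$ into smooth connected pieces $Y$ such that on each $\ev^{-1}(Y)$ we have $\CG=\ev^*\CG_Y$, where $\CG_Y$ has lisse cohomology sheaves. Discard the pieces that contribute nothing.
Let $d-1-c$ be the expected dimension of $\ev^{-1}(Y)$ in the generic fibre. Then $c\geq\max(0,n-3)$, and by \eqref{e:supp} the complex $\CG_Y$ lives in cohomological degrees $\leq c+2$.

By the projection formula, $\Delta(\ev^{-1}(Y))$ is the compactly supported cohomology of $Y$ with coefficients in the tensor product of $\CG_Y$ and a second complex. Up to normalization, the stalks of the second complex are
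the cones $\Delta_{e'-n}(\xi+y)$, for the levels obtained by adding a jet $y\in Y$. Counting degrees, we find:
\begin{equation}\label{e:shift}
\text{if these stalks live in degrees }\geq b,\text{ then }\Delta(\ev^{-1}(Y))\text{ lives in degrees }\geq b+c.
\end{equation}
Here the fibres of $\ev$ contain the loci $\mu\geq(e'-n)/20$, so Corollary \ref{c:dim} lets us ignore the admissibility condition in degrees $\leq i$.

We now apply the induction hypothesis to the level $\xi+y$, whose divisor has degree $|Z|+6n$. Put $n'=\max(1,n-3)$, so that $n'\geq n/4$. Since $\beta n'\geq3N+6001n$, inequality \eqref{e:range} holds for this level,
the degree $e'-n$, and the index $i-n'$. So we may take $b=i-n'+1$ in \eqref{e:shift}.

We conclude that all the pieces contribute in degrees $\geq i$. Only those with $n\in\{2,3\}$ and $c=0$ can contribute in degree $i$.

\ssec{The top-dimensional strata}

\sssec{}

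Let $\Omega_2\subset S_2$ be the locus where $g(t_0)$ lies on a conic through $x_0$ and differs from $x_0$. Let $\Omega_3\subset S_3$ be the locus where $g(t_0)$ lies on no line, and on no conic through $x_0$.
Put $\Omega=\Omega_2\cup\Omega_3$. On $S_2$, the support of $\CG$ lies over the conics through $x_0$. So the pieces with $n\in\{2,3\}$ outside $\Omega$ have $c\geq1$.

Take the closure of the space of sections in the space of stable maps with a marked point over $t_0$. It is proper over the space of quasi-maps. A stable map lying over $\Omega$ has, over $t_0$, a connected
curve of degree $2$ or $3$ that joins $g(t_0)$ to $x_0$. By the definition of $\Omega$, this curve is irreducible. It is therefore a bubble, and the stable map is unobstructed.

Near such a point, the space of stable maps is smooth. Its boundary is a smooth divisor, along which the node over $t_0$ persists. The same holds relative to $\BA^1$. By properness, it follows that $\Omega$ is open in the
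support of $\CG$. The closed complement of $\Omega$ contributes in degrees $>i$ by Sect.~\ref{sss:estimate}. Hence
$$H_i(\Delta(\Omega))\to V_{e'}(x_0)\quad\text{is surjective.}$$

\sssec{}

Let $\wt\Omega$ be the preimage of $\Omega$ in the boundary divisor. By proper base change, $\CG|_\Omega$ is the direct image from $\wt\Omega$ of the Verdier dual of $\CA$, up to shift and twist.
The map $\Ch(\Omega,\CG)\to\Ch(M_{e'}(\xi'))$ is then dual to the restriction map to $R\Gamma(\wt\Omega,\CA)$.

Now $\wt\Omega$ maps to the smooth variety $W$ of irreducible bubbles $\Gamma$ of degree $2$ or $3$ ending at $x_0$. The fibre over a bubble that starts at $y$ is the admissible part of $M_{e'-\deg\Gamma}(\xi,y)$, and $\CA$ is pulled back from $W$.
The cones $\Delta_{e'-\deg\Gamma}(\xi,y)$ live in degrees $\geq i$. The linear dual of $\CA$ lives in degrees $\geq0$, with $H_0=\Ql$.

By Sect.~\ref{sss:conv}, $H_i(\Delta(\Omega))$ is spanned by the groups $V_{e'-\deg\Gamma}(y)$ attached to points $\Gamma\in W$. By the dual description of gluing maps, each of these maps to $V_{e'}(x_0)$ by $\tau_\Gamma$.
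This proves Proposition \ref{p:gen}.\qed

\bigskip
\centerline{\bf Part III: The numerical statement}

\section{Counting rational points}\label{s:count}

In this section $X$ is defined over $K=\BF_q(t)$ and $k=\ol\BF_q$. We deduce Theorem \ref{t:main} from Theorem \ref{t:stab}. The divisor $Z_0$ is defined over $\BF_q$.

\ssec{Betti numbers}

We use the following theorem of Wan and Zhang \cite[Sect.~1.1]{WZ}: a closed subset of $\BA^n$ defined by polynomials of degree $\leq r$ has total compactly supported Betti number less than $3(24r+12)^n$.

\begin{lem}\label{l:betti}
Suppose that $Z$ has a simple point. There is a constant $A'$, depending only on $h$ and $|Z|$, such that $\dim H_i(M_e(\xi))\leq A'\cdot84^{8\beta i}$ for all $i\geq0$ and all $e$.
\end{lem}

\begin{proof}
Put the simple point at $\infty$, and normalize $f\in(k[t]_{\leq e})^4$ by fixing its leading coefficient. Consider the pairs $(f,u)$ with $u\in(k[t]_{<e})^4$, where $f$ satisfies $F(f)=0$ and the level conditions, and $\sum f_ju_j=1$.
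They form a bundle of affine spaces over $M_e(\xi)$, defined by equations of degree $\leq3$ in $8e+4$ variables. So the total Betti number of $M_e(\xi)$ is less than $3\cdot84^{8e+4}$.
By Theorem \ref{t:stab}, in order to bound $H_i$ we may assume that $e\leq1000|Z|+\beta(i+2)+A_0$.
\end{proof}

Enlarge $p_0$ so that $p_0^{1/4}\geq84^{8\beta}$. Let $\xi$ be defined over $\BF_q$, and let $e$ be large. The trace formula gives
\begin{equation}\label{e:trace}
q^{-d_e(\xi)}\,|M_e(\xi)(\BF_q)|=\sum_{i\geq0}(-1)^i\on{Tr}(\on{Frob},H_i(M_e(\xi))).
\end{equation}
By \cite{De}, the eigenvalues on $H_i$ have absolute value $\leq q^{-i/2}$. So the $i$-th term is at most $A'q^{-i/4}$ in absolute value. Put $\delta=1/(4\beta)$. The terms outside the stable range then
contribute $O(q^{-\delta e})$.

\ssec{Proof of point (a)}

Take $Z=Z_0+v$, where $v$ is a good place. Consider the pairs consisting of a geometric point $t$ of $v$ and a connected component of the space of teeth of class $\gamma$ at $x(t)$.
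The number of components at each $t$ is bounded by an absolute constant $r_0$, since these spaces are the fibres of a morphism of finite type over $\BZ$.

Frobenius permutes the pairs, and the length of each orbit divides $r_0!\deg v$. By Lemma \ref{l:rel}(b), each pair defines an operator on homology, and these operators commute. By Theorem \ref{t:stab}, each is an isomorphism in the stable range.
Their product over an orbit commutes with Frobenius.

So the stable terms of \eqref{e:trace} are periodic in $e$, with period $\kappa\, r_0!\deg v$. Sum over the finitely many levels on $Z$ that are defined over $\BF_q$, noting that $d_e(\xi)-e$ does not depend on $e$. We obtain
$$N_X(e)=c_eq^e+O(q^{(1-\delta)e}),$$
with $c_e$ periodic. A periodic function with this property is unique. Using two good places of coprime degrees, we see that $c_e$ has period $m=\kappa\, r_0!$.

\ssec{Proof of point (b)}

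Fix a level $\xi$ on $Z_0$ defined over $\BF_q$. Let $Y=\prod X_t$, where $t$ runs over the geometric points of $S$. The groups $H_i(M_e(\xi,y))$, $y\in Y$, are the stalks of a constructible sheaf $\mathcal H_{i,e}$ on $Y$.
We claim that this sheaf is geometrically constant for $e\geq\beta i+O_{X,S}(1)$.

Let $\Gamma$ be an irreducible bubble of class $\gamma$. By Lemma \ref{l:rel}(c) and Theorem \ref{t:stab}, both $\tau_{\Gamma^{\on{op}}}\tau_\Gamma$ and $\tau_\Gamma\tau_{\Gamma^{\on{op}}}$ are isomorphisms in the stable range. Hence so is $\tau_\Gamma$.

Fix $y_0\in Y$. Let $W$ be the variety of tuples $(\Gamma_t)$ of very free maps of class $\gamma$ that send $0$ to the coordinates of $y_0$. Evaluation at $\infty$ is a smooth map $W\to Y$, and it is surjective by Lemma \ref{l:teeth}(a).
The operators $\prod_t\tau_{\Gamma_t}$, formed in the family over $W$, give a map from a constant sheaf to the pullback of $\mathcal H_{i,e}$. This map is an isomorphism on stalks. So $\mathcal H_{i,e}$ is lisse.
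Since $Y$ is smooth, projective and rational, it is simply connected, and the claim follows.

Thus the stable terms of \eqref{e:trace} for the level $(\xi,y)$ are the same for all $y\in\prod_{v\in S}X_v(\BF_v)$. Summing over $\xi$ and comparing with (a) proves (b).

\ssec{Proof of point (c)}

\sssec{}

Take $Z=Z_0+v$ with $v$ good and $\deg v\leq A$, so that $A'$ depends only on $h$. The group $H_0(M_e(\xi))$ is the permutation representation on the components of dimension $d_e(\xi)$.
Suppose that, for some $\xi$ defined over $\BF_q$ and some $e$ in the stable range for $H_0$, one of these components is fixed by Frobenius. Along a progression of degrees containing $e$, the right-hand side of \eqref{e:trace} is then at least
$$1-A'\sum_{i\geq1}q^{-i/4}.$$
This is positive when $q$ is large in terms of $h$. It remains to find such a component.

\sssec{}

By $(*)$, a point of $X(K)$ lies on no line. Its tangent plane section is an integral singular cubic, and so is $K$-rational. Taking the tangent plane sections at the points of this curve gives Segre's dominant map
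$\psi:\BA^2_K\dashrightarrow X$, of degree at most $6$; see \cite[\S29]{Ma}. As $p>6$, this map is separable.

Choose $a_0\in K^2$ at which $\psi$ is defined, and let $\xi$ be the level of $\psi(a_0)$ on $Z$. For $r$ large enough, $\psi(a_0+a)$ has level $\xi$ whenever $a$ vanishes on $rZ$. Fix a place $v'$ outside $Z$, and let $a$ run over the affine space
$H^0(\CO(nv'-rZ))^2$, with $n$ large.

A dense open subset of this space maps to $M_e(\xi)$ for a single $e$, by a map that is defined over $\BF_q$ and has finite fibres. By Corollary \ref{c:dim}, $e$ tends to infinity with $n$.
For general $a$, separability shows that the variations of $a$ give sections of $T_f(-Z)$ that span it generically. So $f=\psi(a_0+a)$ is unobstructed.

The image of our affine space thus lies in a unique component of $M_e(\xi)$. This component has dimension $d_e(\xi)$ and is fixed by Frobenius. The proof of Theorem \ref{t:main} is complete.\qed

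\end{document}
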